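\documentclass{amsart}

\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\oss}{\mathcal S}
\newcommand{\ost}{\mathcal T}
\newcommand{\osr}{\mathcal R}
\newcommand{\lgG}{{\rm G}}
\newcommand{\lgH}{{\rm H}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\omin}{\otimes_{\rm min}}
\newcommand{\omax}{\otimes_{\rm max}}
\newcommand{\oc}{\otimes_{\rm c}}
\newcommand{\coisubset}{\subseteq_{\rm coi}}
\newcommand{\cstar}{{\rm C}^*}
\newcommand{\cstare}{{\rm C}_{\rm e}^*}
\newcommand{\cstaru}{{\rm C}_{\rm u}^*}

\begin{document}

\title[Commuting and Maximal Tensor Products]{Commuting and Maximal Tensor Products of Operator Systems}
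\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the commuting and the maximal tensor products of two operator systems coincide if and only if the bidual of one of them is a C$^*$-algebra. In particular, the minimal and the maximal tensor products of two finite-dimensional operator systems coincide if and only if one of them is a C$^*$-algebra. We deduce that the Namioka--Phelps system $\cl W_6$ detects nuclearity, and its dual the weak expectation property, among all operator systems; this answers two questions of Kavruk. For the operator systems of arbitrary discrete groups, we show that distinct commuting and maximal tensor products already differ on $3\times3$ matrices, and on $2\times 2$ matrices if one of the generating sets is finite and contains an element of infinite order. No such bound exists for general operator systems.
\end{abstract}

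\maketitle

\section*{Introduction}

This paper determines the pairs of operator systems $\oss$ and $\ost$ for which
\begin{equation}\label{problem}
\oss\oc\ost\,=\,\oss\omax\ost\,.
\end{equation}
The left hand side is governed by pairs of completely positive maps with commuting ranges, and the right hand side by jointly completely positive bilinear maps \cite{KPTT1}. The two agree when one factor is a C$^*$-algebra.

Farenick, Kavruk, Paulsen and Todorov \cite{FKPT} studied \eqref{problem} for the operator systems $\oss(\fu)={\rm span}\{1,u,u^*:u\in\fu\}\subseteq\cstar(\lgG)$, where $\fu$ generates a discrete group $\lgG$. Write $\oss_n$ for the system given by the free generators of $\mathbb F_n$. Their main result \cite[Theorems 3.7 and 3.8]{FKPT} is that the identity map $\oss_n\oc\oss_m\to\oss_n\omax\oss_m$ is never $2$-positive. They also showed that \eqref{problem} fails for the non-commutative cubes $NC(n)$ and $NC(m)$, $n,m\geq2$. Tensor products of further families have since been compared, including Toeplitz and Fej\'er--Riesz systems \cite{F1,F2,KLTS} and non-commutative prisms \cite{FMMS}.

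The strongest general result known to us is due to Kavruk \cite{K3}; see also Kennedy and Shamovich \cite{KS}. It states that $\oss$ satisfies \eqref{problem} for \emph{every} $\ost$ precisely when $\oss$ is a C$^*$-system, that is, when $\oss^{**}$ is a C$^*$-algebra. Thus, if $\oss$ is not a C$^*$-system, then \eqref{problem} fails for some $\ost$. We show that it fails for every $\ost$ that is not a C$^*$-system. More precisely, Theorem \ref{main} asserts that the following statements are equivalent for arbitrary operator systems:
\begin{enumerate}
\item[(i)] $\oss\oc\ost=\oss\omax\ost$;
\item[(ii)] the two tensor products agree on the subspace $\oss\otimes1+1\otimes\ost$;
\item[(iii)] $\oss\otimes 1$ and $1\otimes\ost$ commute in the C$^*$-envelope of $\oss\omax\ost$;
\item[(iv)] $\oss$ or $\ost$ is a C$^*$-system.
\end{enumerate}

In finite dimensions, it follows that $\oss\omin\ost=\oss\omax\ost$ only when one factor is a C$^*$-algebra (Corollary \ref{barker}). This is the operator system analogue of Barker's conjecture, proved by Aubrun, Lami, Palazuelos and Pl\'avala \cite{ALPP}: the minimal and maximal tensor products of two finite-dimensional proper cones agree only when one cone is simplicial. Their theorem does not give ours, since the cone of $\oss\omax\ost$ contains entangled elements in general. We do borrow their plan, which is to locate one configuration in every non-classical factor and then to violate an inequality of CHSH type \cite{CHSH}. Our configuration comes from non-commutative Choquet theory \cite{DK,KS}.

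In Section \ref{s_test} we apply Theorem \ref{main} to test systems. Kavruk \cite{K2,K3} showed that the five-dimensional system $\cl W_6\subseteq\ell^\infty_6$ detects nuclearity among C$^*$-systems, and that its dual detects the weak expectation property among C$^*$-algebras. In \cite{K3} he left open whether either statement holds for all operator systems. Both do (Corollaries \ref{nuclear} and \ref{wep}).

Finally, Section \ref{s_groups} concerns the matrix level at which \eqref{problem} fails. In general this level can be arbitrarily high (Proposition \ref{nobound}). For any two discrete groups it is at most $3$. It is at most $2$ as soon as one of the two generating sets is finite and contains an element of infinite order (Theorem \ref{groups} and Corollary \ref{infinite}). The latter result contains \cite[Theorem 3.8]{FKPT} and cannot be improved. We have not been able to decide whether level $2$ suffices for all pairs of groups (Question \ref{q}).

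\section{Tensor Products and C$^*$-Systems}

In this section, we fix notation and state the results on which our proofs rely. Our general reference is \cite{P}. Operator systems are unital and need not be closed. We write $\M_n(\oss)_+$ for the positive cone of $\M_n(\oss)$, $(E_{kl})$ for the matrix units of $\M_n$, and $\phi^{(n)}$ for the $n$th ampliation of a map $\phi$. The symbol $\coisubset$ denotes a complete order inclusion, and $\cstaru(\oss)$ and $\cstare(\oss)$ are the universal C$^*$-algebra and the C$^*$-envelope of $\oss$.

We use three tensor products from \cite{KPTT1}. Each is symmetric and functorial for completely positive maps.

\smallskip

(a) The tensor product $\oss\omin\ost$ is the spatial one.

\smallskip

(b) An element $Z$ of $\M_n(\oss\omax\ost)$ is positive if, for each $\delta>0$, one can write
\begin{equation}\label{max}
Z+\delta1\,=\,\alpha^*(P\otimes Q)\alpha,\qquad P\in\M_p(\oss)_+,\quad Q\in\M_q(\ost)_+,\quad \alpha\in\M_{pq,n}.
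\end{equation}

(c) An element of $\M_n(\oss\oc\ost)$ is positive if its image under $s\otimes t\mapsto\phi(s)\psi(t)$ is positive whenever $\phi$ and $\psi$ are completely positive maps into some $\B(\cl H)$ with commuting ranges. By \cite[Theorem 6.4]{KPTT1},
\begin{equation}\label{c}
\oss\oc\ost\,\coisubset\,\cstaru(\oss)\omax\cstaru(\ost)\,.
\end{equation}

The cones of max are contained in those of c, which are contained in those of min. If one factor is a finite-dimensional C$^*$-algebra, then all three tensor products agree.

Following Kirchberg and Wassermann \cite{KW}, we call $\oss$ a \emph{C$^*$-system} if $\oss^{**}$ is unitally completely order isomorphic to a C$^*$-algebra. When we say that an operator system \emph{is} a C$^*$-algebra, such an isomorphism is understood. A finite-dimensional C$^*$-system is thus a C$^*$-algebra.

\begin{theorem}\label{kavruk} {\rm (\cite[Theorem 2.3]{K3})}
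An operator system $\oss$ is a C$^*$-system if and only if $\oss\oc\ost=\oss\omax\ost$ for every operator system $\ost$.
\end{theorem}

A unital $*$-representation $\pi:\cstaru(\oss)\to\B(\cl H)$ has the \emph{unique extension property} if no other completely positive map $\cstaru(\oss)\to\B(\cl H)$ agrees with $\pi$ on $\oss$. This property passes to direct sums \cite[Proposition 4.4]{A2}. The next result is the dilation theorem of Dritschel and McCullough.

\begin{theorem}\label{dilation} {\rm (\cite{DM}; see also \cite{A1,DK})}
Every unital completely positive map $\oss\to\B(\cl K)$ has the form $V^*\pi(\cdot)V$, where $V$ is an isometry and $\pi$ is a representation of $\cstaru(\oss)$ with the unique extension property.
\end{theorem}

\section{The General Case}

The main theorem rests on three lemmas. The first finds two orthogonal states that $\oss$ cannot tell apart. It is a variant of Kennedy and Shamovich's description of C$^*$-systems by the uniqueness of maximal representing states \cite{KS}.

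\begin{lemma}\label{states}
Suppose that $\oss$ is not a C$^*$-system. Then there exist a representation $\pi:\cstaru(\oss)\to\B(\cl H)$ with the unique extension property and unit vectors $\xi_0,\xi_1\in\cl H$ such that:
\begin{enumerate}
\item[(i)] $\langle\pi(s)\xi_0,\xi_0\rangle=\langle\pi(s)\xi_1,\xi_1\rangle$ for all $s\in\oss$;
\item[(ii)] for each $\varepsilon>0$ there are positive invertible $a_0,a_1\in\cstaru(\oss)$ with $a_0+a_1=1$ and $\langle\pi(a_i)\xi_i,\xi_i\rangle>1-\varepsilon$, $i=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{dilation} to the direct sum of all unital completely positive maps from $\oss$ into matrix algebras, and let $\pi$ be an infinite multiple of the resulting representation. Then $\pi$ has the unique extension property, and each normal state of $\cl N=\pi(\cstaru(\oss))''$ is a vector state. Moreover, each completely positive map $\oss\to\M_n$ has the form $V^*\pi(\cdot)V$ for some operator $V:\mathbb C^n\to\cl H$.

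Define $R:\cl N_*\to\oss^*$ by $R(\mu)=\mu\circ\pi|_\oss$. By the last observation, $R^{(n)}$ maps the cone of normal completely positive maps $\cl N\to\M_n$ onto the cone of completely positive maps $\oss\to\M_n$. In particular, $R$ is surjective, because states span $\oss^*$. If $R$ were injective, it would be an isomorphism of Banach spaces and of matrix ordered spaces. Then $R^*:\oss^{**}\to\cl N$ would be a unital complete order isomorphism, contrary to the hypothesis.

The kernel of $R$ is self-adjoint, so it contains a hermitian functional $\mu\neq0$. Let $\mu=\mu_0-\mu_1$ be its Jordan decomposition. As $\mu(1)=0$, we may rescale so that $\mu_0$ and $\mu_1$ are states. Vectors $\xi_0,\xi_1$ that implement these states satisfy (i).

The support projection $p\in\cl N$ of $\mu_0$ satisfies $\mu_0(p)=\mu_1(1-p)=1$. By Kaplansky's density theorem, $p$ is a strong limit of operators $\pi(a)$ with $0\leq a\leq1$. For a suitable such $a$ and a small $\delta>0$, the elements $a_0=\delta1+(1-2\delta)a$ and $a_1=1-a_0$ satisfy (ii).
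\end{proof}

The second lemma lets us replace elements of $\cstaru(\oss)$ by matrices over $\oss$. It is a form of the Hahn--Banach description of convex envelopes in the work of Davidson and Kennedy \cite{DK}.

\begin{lemma}\label{envelope}
Let $\pi:\cstaru(\oss)\to\B(\cl H)$ have the unique extension property. Let $d=d^*\in\cstaru(\oss)$, $0\neq\zeta\in\cl H$ and $\varepsilon>0$. Then there exist $n\in\mathbb N$, $s\in\M_n(\oss)$ and $\eta\in\cl H^n$, with first coordinate $\zeta$, such that
\[
s\,\geq\,E_{11}\otimes d\quad\mbox{and}\quad
\langle\pi^{(n)}(s)\eta,\eta\rangle\,<\,\langle\pi(d)\zeta,\zeta\rangle+\varepsilon\,.
\]
\end{lemma}

\begin{proof}
We may assume that $\|\zeta\|=1$. Let $L\subseteq\cl H$ be a finite-dimensional subspace containing $\zeta$, and let $\eta=(\eta_1,\dots,\eta_n)$ be an orthonormal basis of $L$ with $\eta_1=\zeta$. For hermitian $x\in\M_n(\cstaru(\oss))$, set
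\[
\gamma_L(x)\,=\,\inf\{\langle\pi^{(n)}(s)\eta,\eta\rangle\,:\,s\in\M_n(\oss),\ s\geq x\}\,.
\]
This functional is finite and sublinear. By the Hahn--Banach theorem, there is a real linear functional $f\leq\gamma_L$ with $f(E_{11}\otimes d)=\gamma_L(E_{11}\otimes d)$. The inequality $f\leq\gamma_L$ implies that $f$ is positive and that $f(s)=\langle\pi^{(n)}(s)\eta,\eta\rangle$ for hermitian $s\in\M_n(\oss)$.

Extend $f$ complex linearly. By \cite[Theorem 6.1]{P}, the formula
\[
\langle\psi_L(a)\eta_l,\eta_k\rangle\,=\,f(E_{kl}\otimes a)
\]
defines a completely positive map $\psi_L:\cstaru(\oss)\to\B(L)\subseteq\B(\cl H)$. On $\oss$, this map is the compression of $\pi$ to $L$. As $L$ increases, every point-weak$^*$ cluster point of the bounded net $(\psi_L)$ is completely positive and agrees with $\pi$ on $\oss$, so it equals $\pi$. Hence
\[
\gamma_L(E_{11}\otimes d)\,=\,\langle\psi_L(d)\zeta,\zeta\rangle\,\longrightarrow\,\langle\pi(d)\zeta,\zeta\rangle\,,
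\]
and any sufficiently large $L$ gives the result.
\end{proof}

The third lemma produces a functional that is positive on the maximal tensor product. Its sign pattern is that of the CHSH inequality \cite{CHSH}. We regard an element $Z$ of $\M_{4n}(\oss\otimes\ost)$ as a $4\times4$ matrix of $n\times n$ blocks, with rows and columns labelled $0,1,0',1'$.

\begin{lemma}\label{functional}
Let $\pi:\oss\to\B(\cl H)$ and $\rho:\ost\to\B(\cl K)$ be completely positive. Suppose that $\xi_0,\xi_1\in\cl H$ and $\xi_0',\xi_1'\in\cl K$ satisfy
\[
\langle\pi(s)\xi_0,\xi_0\rangle=\langle\pi(s)\xi_1,\xi_1\rangle,\qquad
\langle\rho(t)\xi_0',\xi_0'\rangle=\langle\rho(t)\xi_1',\xi_1'\rangle
\]
for all $s\in\oss$ and $t\in\ost$. For $i,j\in\{0,1\}$, let $\eta_i\in\cl H^n$ and $\eta_j'\in\cl K^n$ be arbitrary, and consider the vectors $x_{ij}=\eta_i\otimes\xi_j'$ and $y_{ij}=\xi_i\otimes\eta_j'$ in $(\cl H\otimes\cl K)^n$. With $\Theta=(\pi\otimes\rho)^{(n)}$, set
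\begin{multline*}
F(Z)\,=\,\sum_{i}\langle\Theta(Z_{ii})x_{i0},x_{i0}\rangle+\sum_j\langle\Theta(Z_{j'j'})y_{0j},y_{0j}\rangle\\
+\sqrt2\,\Re\sum_{i,j}(-1)^{ij}\langle\Theta(Z_{ij'})y_{ij},x_{ij}\rangle\,.
\end{multline*}
Then $F(Z)\geq0$ for every $Z\in\M_{4n}(\oss\omax\ost)_+$.
\end{lemma}

\begin{proof}
As $F$ is real linear, \eqref{max} allows us to assume that $Z=\alpha^*(P\otimes Q)\alpha$, with $P\in\M_p(\oss)_+$ and $Q\in\M_q(\ost)_+$. Let $\alpha_0,\alpha_1,\alpha_{0'},\alpha_{1'}\in\M_{pq,n}$ be the block columns of $\alpha$.

Put $P_0=\pi^{(p)}(P)^{1/2}$. The entries of $P$ lie in $\oss$, so
\[
\|P_0(\lambda\otimes\xi_0)\|\,=\,\|P_0(\lambda\otimes\xi_1)\|,\qquad\lambda\in\mathbb C^p.
\]
An isometry between finite-dimensional subspaces extends to a unitary. Hence there is a unitary $U$ on $\mathbb C^p\otimes\cl H$ such that $P_1=UP_0$ satisfies
\[
P_0(\lambda\otimes\xi_0)=P_1(\lambda\otimes\xi_1)\quad(\lambda\in\mathbb C^p),\qquad P_0^*P_0=P_1^*P_1=\pi^{(p)}(P)\,.
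\]
In the same way, we obtain operators $Q_0,Q_1$ on $\mathbb C^q\otimes\cl K$ with
\[
Q_0(\mu\otimes\xi_0')=Q_1(\mu\otimes\xi_1')\quad(\mu\in\mathbb C^q),\qquad Q_0^*Q_0=Q_1^*Q_1=\rho^{(q)}(Q)\,.
\]

In $(\mathbb C^p\otimes\cl H)\otimes(\mathbb C^q\otimes\cl K)$, consider the vectors
\[
u_i\,=\,(P_i\otimes Q_j)(\alpha_i\otimes I)x_{ij},\qquad v_j\,=\,(P_i\otimes Q_j)(\alpha_{j'}\otimes I)y_{ij}\,.
\]
The vector $u_i$ does not depend on $j$. Indeed, it is a finite sum of vectors $P_i\omega\otimes Q_j(\mu\otimes\xi_j')$ in which $\omega$ and $\mu$ do not depend on $j$. Similarly, $v_j$ does not depend on $i$. We may therefore compute $\langle v_j,u_i\rangle$ using the same pair $(i,j)$ in both vectors. This gives $\langle v_j,u_i\rangle=\langle\Theta(Z_{ij'})y_{ij},x_{ij}\rangle$. Likewise, the first two sums in $F(Z)$ are $\sum_i\|u_i\|^2$ and $\sum_j\|v_j\|^2$. Thus,
\[
F(Z)\,=\,\Big\|u_0+\frac{v_0+v_1}{\sqrt2}\Big\|^2+\Big\|u_1+\frac{v_0-v_1}{\sqrt2}\Big\|^2\,\geq\,0\,.\qedhere
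\]
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For any operator systems $\oss$ and $\ost$, the following statements are equivalent:
\begin{enumerate}
\item $\oss\oc\ost=\oss\omax\ost$;
\item $\oss\oc\ost$ and $\oss\omax\ost$ induce the same operator system structure on $\oss\otimes1+1\otimes\ost$;
\item $s\otimes1$ and $1\otimes t$ commute in $\cstare(\oss\omax\ost)$ for all $s\in\oss$ and $t\in\ost$;
\item $\oss$ or $\ost$ is a C$^*$-system.
\end{enumerate}
\end{theorem}

\begin{proof}
$(4)\Rightarrow(1)$. This is contained in Theorem \ref{kavruk}.

$(1)\Rightarrow(3)$. By \eqref{c}, $\cstaru(\oss)\omax\cstaru(\ost)$ is a C$^*$-cover of $\oss\omax\ost$. The two factors commute in this algebra, and hence in its quotient $\cstare(\oss\omax\ost)$.

$(3)\Rightarrow(2)$. The maps $s\mapsto s\otimes1$ and $t\mapsto1\otimes t$ into $\cstare(\oss\omax\ost)$ are unital and completely positive, and have commuting ranges. Their product is completely positive on $\oss\oc\ost$ and fixes $\oss\otimes1+1\otimes\ost$. So every matrix over this subspace that is positive for c is positive for max. The converse always holds.

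$(2)\Rightarrow(4)$. Suppose that neither $\oss$ nor $\ost$ is a C$^*$-system, and let $\varepsilon=1/10$. Lemma \ref{states} provides $\pi,\xi_i,a_i$ for $\oss$ and $\rho,\xi_j',b_j$ for $\ost$. The numbers
\[
\kappa_i=\langle\pi(a_i)\xi_i,\xi_i\rangle\quad\mbox{and}\quad\kappa_j'=\langle\rho(b_j)\xi_j',\xi_j'\rangle
\]
lie in $(1-\varepsilon,1]$. Apply Lemma \ref{envelope} with $d=a_i^{-1}$ and $\zeta=\pi(a_i)\xi_i$, for which $\langle\pi(d)\zeta,\zeta\rangle=\kappa_i$. We obtain $s_i\in\M_n(\oss)$ and $\eta_i\in\cl H^n$, with first coordinate $\pi(a_i)\xi_i$, such that
\[
s_i\geq E_{11}\otimes a_i^{-1}\quad\mbox{and}\quad\langle\pi^{(n)}(s_i)\eta_i,\eta_i\rangle<1+\varepsilon\,.
\]
Similarly, there are $t_j\in\M_n(\ost)$ and $\eta_j'\in\cl K^n$, with first coordinate $\rho(b_j)\xi_j'$, such that
\[
t_j\geq E_{11}\otimes b_j^{-1}\quad\mbox{and}\quad\langle\rho^{(n)}(t_j)\eta_j',\eta_j'\rangle<1+\varepsilon\,.
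\]
By padding with zeros, we may use the same $n$ in all four cases. Let $E=E_{11}\otimes1\otimes1$ and
\[
Y\,=\,\begin{bmatrix}s_0\otimes1&0&-E&-E\\0&s_1\otimes1&-E&E\\-E&-E&1\otimes t_0&0\\-E&E&0&1\otimes t_1\end{bmatrix}\,\in\,\M_{4n}(\oss\otimes1+1\otimes\ost)\,.
\]

We claim that $Y$ is positive in $\M_{4n}(\oss\oc\ost)$. By \eqref{c}, we may work in $\cstaru(\oss)\omax\cstaru(\ost)$. There $Y$ dominates a matrix which, after the deletion of zero rows and columns, is
\[
Y_0\,=\,\begin{bmatrix}a_0^{-1}\otimes1&0&-1&-1\\0&a_1^{-1}\otimes1&-1&1\\-1&-1&1\otimes b_0^{-1}&0\\-1&1&0&1\otimes b_1^{-1}\end{bmatrix}.
\]
Because $a_0+a_1=1$ and $b_0+b_1=1$, the matrix $Y_0$ is the sum over $i,j\in\{0,1\}$ of the matrices
\[
\begin{bmatrix}a_i^{-1}\otimes b_j&-(-1)^{ij}\\-(-1)^{ij}&a_i\otimes b_j^{-1}\end{bmatrix},
\]
placed in the rows and columns $i$ and $j'$. Each of these is positive, since its diagonal entries are positive and inverse to each other. This proves the claim.

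On the other hand, in the notation of Lemma \ref{functional},
\[
\langle\Theta(Y_{ij'})y_{ij},x_{ij}\rangle\,=\,-(-1)^{ij}\langle\xi_i\otimes\rho(b_j)\xi_j',\,\pi(a_i)\xi_i\otimes\xi_j'\rangle\,=\,-(-1)^{ij}\kappa_i\kappa_j'\,.
\]
Consequently,
\[
F(Y)\,<\,4(1+\varepsilon)-4\sqrt2\,(1-\varepsilon)^2\,=\,4(1.1-0.81\sqrt2)\,<\,0\,.
\]
By Lemma \ref{functional}, $Y$ is not positive in $\M_{4n}(\oss\omax\ost)$, and so (2) fails.
\end{proof}

Statement (3) gives the following extension of \cite[Theorem 3.9]{FKPT}.

\begin{corollary}
If neither $\oss$ nor $\ost$ is a C$^*$-system, then no $*$-isomorphism from $\cstare(\oss\omax\ost)$ onto $\cstare(\oss)\omax\cstare(\ost)$ fixes $\oss\otimes\ost$.
\end{corollary}

\section{Nuclear Pairs and Test Systems}\label{s_test}

Since c lies between min and max, Theorem \ref{main} shows that $\oss\omin\ost=\oss\omax\ost$ forces one factor to be a C$^*$-system. In finite dimensions this gives a complete classification.

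\begin{corollary}\label{barker}
For finite-dimensional operator systems $\oss$ and $\ost$, the following statements are equivalent:
\begin{enumerate}
\item $\oss\omin\ost=\oss\omax\ost$;
\item $\oss\oc\ost=\oss\omax\ost$;
\item $\oss$ or $\ost$ is a C$^*$-algebra.
\end{enumerate}
\end{corollary}

We next consider some particular finite-dimensional systems. Let $NC(2)$ be the operator system of the two canonical generators of $\mathbb Z_2*\mathbb Z_2$. The Namioka--Phelps systems \cite{NP,K2} are
\[
\cl W_{2n}\,=\,\{(a_k)\in\ell^\infty_{2n}\,:\,a_1+\dots+a_n=a_{n+1}+\dots+a_{2n}\},\qquad n\geq2\,.
\]
The positive cone of $\cl W_{2n}$ has $n^2$ extreme rays, a finite number exceeding its dimension $2n-1$. Hence $\cl W_{2n}$ is not a C$^*$-algebra. Nor is $\oss(\fu)$ when $\fu$ is a finite generating set of an infinite group $\lgG$, because its C$^*$-envelope is $\cstar(\lgG)$ \cite[Proposition 2.2]{FKPT}.

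Namioka and Phelps \cite{NP} showed that tensoring with a square recognises Choquet simplices. C$^*$-systems correspond to non-commutative simplices \cite{KS}, so the case $\osr=\cl W_4$ below is the non-commutative form of their theorem.

\begin{corollary}\label{square}
Let $\osr$ be one of $\oss_1$, $NC(2)$ and $\cl W_4$. An operator system $\ost$ is a C$^*$-system if and only if $\ost\omin\osr=\ost\omax\osr$.
\end{corollary}

\begin{proof}
In each case $\ost\omin\osr=\ost\oc\osr$ for all $\ost$, by \cite[Proposition 3.3, Theorem 6.3]{FKPT} and \cite{K2}. As $\osr$ is not a C$^*$-system, Theorem \ref{main} applies.
\end{proof}

An operator system is \emph{nuclear} if its minimal and maximal tensor products with every operator system agree. The next two results settle the questions from \cite{K3} mentioned in the Introduction.

\begin{corollary}\label{nuclear}
An operator system $\ost$ is nuclear if and only if $\ost\omin\cl W_6=\ost\omax\cl W_6$.
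\end{corollary}

\begin{proof}
Necessity is clear. If the equality holds, then $\ost$ is a C$^*$-system by Theorem \ref{main}. By \cite[Theorem 3.1]{K3}, a C$^*$-system that satisfies this equality is nuclear.
\end{proof}

An operator system $\ost$ has the \emph{weak expectation property} if the inclusion $\ost\to\ost^{**}$ extends to a completely positive map on the injective envelope $I(\ost)$. The tensor product el is defined by $\ost\otimes_{\rm el}\osr\coisubset I(\ost)\omax\osr$. We need three known facts.

\smallskip

(a) The weak expectation property of $\ost$ is equivalent to the equality $\ost\otimes_{\rm el}\osr=\ost\omax\osr$ for all $\osr$. It implies that $\ost\omin\osr=\ost\omax\osr$ whenever $\osr$ is the dual of an operator subsystem of a matrix algebra \cite[Theorem 2.2]{K3}.

\smallskip

(b) If $\ost\omin\cstar(\mathbb F_\infty)=\ost\omax\cstar(\mathbb F_\infty)$, then $\ost\otimes_{\rm el}\osr=\ost\oc\osr$ for all $\osr$ \cite[Section 7]{KPTT2}.

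\smallskip

(c) The dual $\cl W_6^d=\ell^\infty_6/{\rm span}\{(1,1,1,-1,-1,-1)\}$ is completely order isomorphic to $\oss(\fu)$, where $\fu$ consists of the two canonical generators of $\mathbb Z_3*\mathbb Z_3$ \cite[Section 4]{K1}.

\begin{corollary}\label{wep}
An operator system $\ost$ has the weak expectation property if and only if $\ost\omin\cl W_6^d=\ost\omax\cl W_6^d$.
\end{corollary}

\begin{proof}
Necessity follows from (a). Assume the equality, and let $\lgG=\mathbb Z_3*\mathbb Z_3$. By (c) and Theorem \ref{main}, $\ost$ is a C$^*$-system.

We now use Pisier's multiplicative domain argument \cite{Pi}, as Kavruk does in \cite{K1}. By \cite[Section 6]{KPTT1}, we have
\[
\ost\omax\cstar(\lgG)\,\coisubset\,\cstaru(\ost)\omax\cstar(\lgG)\,\subseteq\,\B(\cl H)
\]
for some Hilbert space $\cl H$. By assumption, the resulting map $\ost\omin\oss(\fu)\to\B(\cl H)$ is completely positive. Extend it to a completely positive map $\Phi$ on $\cstaru(\ost)\omin\cstar(\lgG)$. The unitaries $1\otimes u$, $u\in\fu$, are sent to unitaries, so $1\otimes\cstar(\lgG)$ lies in the multiplicative domain of $\Phi$. Thus $\Phi$ is the identity on $\ost\otimes\cstar(\lgG)$, and $\ost\omin\cstar(\lgG)=\ost\omax\cstar(\lgG)$.

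The group $\lgG$ contains $\mathbb F_\infty$, and there is a conditional expectation of $\cstar(\lgG)$ onto $\cstar(\mathbb F_\infty)$. Hence the hypothesis of (b) holds. By (b) and Theorem \ref{kavruk}, $\ost\otimes_{\rm el}\osr=\ost\oc\osr=\ost\omax\osr$ for all $\osr$, and (a) completes the proof.
\end{proof}

\section{Matrix Levels and Discrete Groups}\label{s_groups}

The proof of Theorem \ref{main} gives no bound on the size of the matrix $Y$. This is unavoidable, even in finite dimensions.

\begin{proposition}\label{nobound}
For each $k\geq2$ there is a finite-dimensional operator system $\ost$ such that the identity map $NC(2)\oc\ost\to NC(2)\omax\ost$ is $k$-positive but not completely positive.
\end{proposition}

\begin{proof}
Choi \cite{C} showed that the unital map
\[
\phi(x)\,=\,\frac{k\,{\rm Tr}(x)I-x}{k^2+k-1}
\]
on $\M_{k+1}$ is $k$-positive but not completely positive. Let $\ost=\{x\oplus\phi(x):x\in\M_{k+1}\}$, and let $\theta:\ost\to\M_{k+1}$ be the first coordinate map. Then $\theta$ is a unital completely positive bijection whose inverse is $k$-positive but not completely positive. If $\ost$ were a C$^*$-algebra, the Schwarz inequalities for $\theta$ and $\theta^{-1}$ would make $\theta$ a $*$-isomorphism, which is impossible. By Theorem \ref{main}, the identity map in question is not completely positive.

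Let $Z\in\M_k(NC(2)\oc\ost)_+$ and $\delta>0$. Then $({\rm id}\otimes\theta)^{(k)}(Z+\delta1)$ is strictly positive in $\M_{k(k+1)}(NC(2))$. Since $NC(2)$ is a complete quotient of $\ell^\infty_4$, this element has the form $\sum_{r=1}^4p_r\otimes X_r$ with $p_r\in NC(2)_+$ and $X_r\in\M_k(\M_{k+1})_+$ \cite[Propositions 1.5 and 5.9]{FKPT}. Therefore
\[
Z+\delta1\,=\,\sum_{r=1}^4p_r\otimes(\theta^{-1})^{(k)}(X_r)\,,
\]
which is positive in $\M_k(NC(2)\omax\ost)$.
\end{proof}

For the rest of the paper, $\fu$ and $\fv$ are arbitrary generating sets of discrete groups $\lgG$ and $\lgH$. We write $e$ for the identity of a group and $\bar\fu=\{e\}\cup\fu\cup\fu^{-1}$, so that $\oss(\fu)$ is the linear span of $\bar\fu$. Let $\tau$ be the canonical trace of $\cstar(\lgG)$, and let $\hat x(g)=\tau(xg^{-1})$. Then $\hat x(g)=0$ whenever $x\in\oss(\fu)$ and $g\notin\bar\fu$.

If $\bar\fv\neq\lgH$, then $\bar\fv$ is not a subgroup, and so there are $h_0,h_1\in\bar\fv$ with $h_0^{-1}h_1\notin\bar\fv$. The elements $e,h_0,h_1$ are necessarily distinct. The following lemma plays the role that \cite[Lemma 3.6]{FKPT} plays for $\oss_1$.

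\begin{lemma}\label{split}
Let $h_0,h_1\in\bar\fv$ satisfy $h_0^{-1}h_1\notin\bar\fv$, and let $\osr$ be an operator system. Suppose that $Z=\sum_hZ_h\otimes h$ is positive in $\M_n(\osr\omax\oss(\fv))$, where $Z_h\in\M_n(\osr)$. Then, for each $\delta>0$, there are $r_0,r_1\in\M_n(\osr)$ such that
\[
r_0+r_1=Z_e+\delta1\quad\mbox{and}\quad\begin{bmatrix}r_j&Z_{h_j}\\Z_{h_j}^*&Z_e+\delta1\end{bmatrix}\geq0,\quad j=0,1\,.
\]
\end{lemma}

\begin{proof}
Write $Z+\delta1=\alpha^*(P\otimes Q)\alpha$ as in \eqref{max}, with $Q=\sum_hQ_h\otimes h$ and $Q_h\in\M_q$. Apply the left regular representation to $Q$, and compress to the basis vectors indexed by $e,h_0^{-1},h_1^{-1}$. This gives
\[
\begin{bmatrix}Q_e&Q_{h_0}&Q_{h_1}\\Q_{h_0}^*&Q_e&0\\Q_{h_1}^*&0&Q_e\end{bmatrix}\,\geq\,0\,.
\]
Taking the Schur complement, we obtain $Q_e\geq\sum_jQ_{h_j}Q_e^\dagger Q_{h_j}^*$, where $Q_e^\dagger$ is the generalised inverse of $Q_e$. Put $R_0=Q_{h_0}Q_e^\dagger Q_{h_0}^*$ and $R_1=Q_e-R_0$. Then
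\[
\begin{bmatrix}R_j&Q_{h_j}\\Q_{h_j}^*&Q_e\end{bmatrix}\,\geq\,0,\qquad j=0,1,
\]
and the elements $r_j=\alpha^*(P\otimes R_j)\alpha$ have the required properties.
\end{proof}

\begin{theorem}\label{groups}
If $\bar\fu=\lgG$ or $\bar\fv=\lgH$, then $\oss(\fu)\oc\oss(\fv)=\oss(\fu)\omax\oss(\fv)$. Otherwise, the identity map $\iota:\oss(\fu)\oc\oss(\fv)\to\oss(\fu)\omax\oss(\fv)$ has the following properties:
\begin{enumerate}
\item $\iota$ is not $3$-positive;
\item $\|\iota^{(2)}\|\geq\sqrt2$;
\item if there is $z\in\bar\fu$ with $z^2\notin\bar\fu$, then $\iota$ is not $2$-positive.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\bar\fu=\lgG$, then $\oss(\fu)$ is dense in $\cstar(\lgG)$ and is therefore a C$^*$-system. The same applies to $\fv$, and the first assertion follows from Theorem \ref{kavruk}. Otherwise, choose $g_0,g_1\in\bar\fu$ with $w=g_0^{-1}g_1\notin\bar\fu$, and $h_0,h_1\in\bar\fv$ with $h_0^{-1}h_1\notin\bar\fv$.

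(1) Let $x_j=g_0^*+(-1)^jg_1^*\in\oss(\fu)$ and
\[
Z\,=\,\begin{bmatrix}4&x_0\otimes h_0&x_1\otimes h_1\\x_0^*\otimes h_0^*&1&0\\x_1^*\otimes h_1^*&0&1\end{bmatrix}.
\]
The elements $g_i$ and $h_j$ are contractions in the universal C$^*$-algebras, where consequently $x_0x_0^*+x_1x_1^*=2g_0^*g_0+2g_1^*g_1\leq4$. By \eqref{c}, $Z$ is positive for c.

Suppose that $Z$ is positive for max, and let $r_0,r_1$ be given by Lemma \ref{split}. Their $(1,1)$ entries $\rho_0,\rho_1\in\oss(\fu)$ satisfy
\[
\rho_0+\rho_1=4+\delta\quad\mbox{and}\quad\begin{bmatrix}\rho_j&x_j\\x_j^*&1+\delta\end{bmatrix}\geq0\,.
\]
In $\cstar(\lgG)$ we thus have $\rho_j\geq x_jx_j^*/(1+\delta)$ and $x_0x_0^*+x_1x_1^*=4$. It follows that
\[
0\,\leq\,\rho_0-\frac{x_0x_0^*}{1+\delta}\,\leq\,4+\delta-\frac4{1+\delta}\,.
\]
Letting $\delta\to0$, we see that $x_0x_0^*=2+w+w^{-1}$ lies in the closure of $\oss(\fu)$. This is impossible, because its Fourier coefficient at $w$ is not zero.

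(2) Let $W=[(-1)^{ij}g_i^*\otimes h_j]_{i,j=0}^1$. In the C$^*$-algebra of \eqref{c},
\[
W\,=\,{\rm diag}(g_0^*\otimes1,g_1^*\otimes1)\begin{bmatrix}1&1\\1&-1\end{bmatrix}{\rm diag}(1\otimes h_0,1\otimes h_1)\,,
\]
so the norm of $W$ for c is at most $\sqrt2$. Let $\lambda$ be its norm for max, and apply Lemma \ref{split} to $\left[\begin{smallmatrix}\lambda&W\\W^*&\lambda\end{smallmatrix}\right]$. The upper left $2\times2$ corners $\rho_j\in\M_2(\oss(\fu))$ of the matrices $r_j$ satisfy
\[
\rho_0+\rho_1=(\lambda+\delta)I\quad\mbox{and}\quad
\rho_j\,\geq\,\frac1{\lambda+\delta}\begin{bmatrix}1&(-1)^jw\\(-1)^jw^{-1}&1\end{bmatrix}.
\]
Let $(\chi_g)$ be the standard basis of $\ell^2(\lgG)$, and evaluate the last inequality at the vector $(\chi_w,(-1)^j\chi_e)$. The entries of $\rho_j$ have zero coefficient at $w$, so we obtain $(\tau\otimes{\rm Tr})(\rho_j)\geq4/(\lambda+\delta)$. Summing over $j$ gives $2(\lambda+\delta)\geq8/(\lambda+\delta)$, and hence $\lambda\geq2$.

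(3) Identify $\oss_1$ with ${\rm span}\{\bar\zeta,1,\zeta\}\subseteq C(\mathbb T)$. Let $d=(h_0-h_1)/4$, and define the following functions of $\zeta\in\mathbb T$:
\begin{gather*}
c_j=\tfrac12\big(1+(-1)^j\Re\zeta\big),\qquad v=c_0h_0+c_1h_1,\qquad\lambda=30+(d-d^*)(\zeta-\bar\zeta),\\
U=\begin{bmatrix}1&\zeta\\1&-\zeta\end{bmatrix},\qquad\tilde Z=\begin{bmatrix}\lambda&v\\v^*&\frac1{28}\end{bmatrix},\qquad Z=U^*\tilde ZU\,.
\end{gather*}
The diagonal entries of $Z$ are $\lambda\pm(v+v^*)+\frac1{28}$, and its $(1,2)$ entry is $\zeta(\lambda-v+v^*-\frac1{28})$. The coefficient of $\zeta$ in $v$ is $d$, so the coefficient of $\zeta$ in $\lambda-v+v^*$ vanishes. Hence $Z\in\M_2(\oss_1\otimes\oss(\fv))$.

For every $\zeta$, we have $\lambda=\lambda^*\geq28$ and $\|v\|\leq c_0+c_1=1$. Thus $Z$ is positive for min. It is then positive for c, because $\oss_1\omin\osr=\oss_1\oc\osr$ for all $\osr$ \cite[Proposition 3.3]{FKPT}. We now substitute $z$ for $\zeta$ throughout. By functoriality, $Z$ becomes a positive element of $\M_2(\oss(\fu)\oc\oss(\fv))$.

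Suppose that $Z$ is positive for max, and let $r_0,r_1\in\M_2(\oss(\fu))$ be given by Lemma \ref{split}. Since $U/\sqrt2$ is unitary, we may write $r_j=U^*\tilde r_jU$ with $\tilde r_j\in\M_2(\cstar(\lgG))_+$. Put $N=30+\delta/2$ and $t=\frac1{28}+\delta/2$. The coefficient of $e$ in $\tilde Z$ is ${\rm diag}(30,\frac1{28})$, and the coefficient of $h_j$ in $\tilde Z$ has $(1,2)$ entry $c_j$. Denoting the $(1,1)$ entry of $\tilde r_j$ by $\rho_j$, we obtain
\[
\tilde r_0+\tilde r_1={\rm diag}(N,t)\quad\mbox{and}\quad\begin{bmatrix}\rho_j&c_j\\c_j&t\end{bmatrix}\geq0\,.
\]

We estimate $\hat\rho_0(z)$ in two ways. First, write $\tilde r_0=\left[\begin{smallmatrix}\rho_0&\beta\\\beta^*&\gamma\end{smallmatrix}\right]$. From $0\leq\tilde r_0\leq{\rm diag}(N,t)$ we get $\|\beta\|\leq\sqrt{Nt}$ and $\|\gamma\|\leq t$. The $(1,2)$ entry of $r_0$ is $(\rho_0+\beta^*-\beta-\gamma)z$. It lies in $\oss(\fu)$, so its coefficient at $z^2$ is zero. Therefore
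\begin{equation}\label{upper}
|\hat\rho_0(z)|\,\leq\,2\sqrt{Nt}+t\,.
\end{equation}

Secondly, none of $z,z^2,z^3$ equals $e$, since $z^2\notin\bar\fu$. With $y=\Re z$, we thus have $\tau(y)=\tau(y^3)=0$ and $\tau(y^2)=\frac12$. As $c_j\geq0$ and $\rho_j\geq c_j^2/t$,
\[
\tau(2c_j\rho_j)\,\geq\,\frac{\tau\big((1+(-1)^jy)^3\big)}{4t}\,=\,\frac5{8t}\,.
\]
Summing over $j$ and using $\rho_1=N-\rho_0$, we find that
\begin{equation}\label{lower}
N+2\,\Re\hat\rho_0(z)\,\geq\,\frac5{4t}\,.
\end{equation}
Combine \eqref{upper} with \eqref{lower} and let $\delta\to0$. This yields
\[
35\,\leq\,30+4\sqrt{30/28}+\tfrac1{14}\,<\,34.3\,,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{infinite}
Suppose that $\fu$ is finite and contains an element of infinite order, and that $\bar\fv\neq\lgH$. Then the identity map $\oss(\fu)\oc\oss(\fv)\to\oss(\fu)\omax\oss(\fv)$ is not $2$-positive.
\end{corollary}

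\begin{proof}
Let $u\in\fu$ have infinite order. Apply Theorem \ref{groups}(3) to $z=u^m$, where $m$ is the largest integer with $u^m\in\bar\fu$.
\end{proof}

Taking both groups to be free recovers \cite[Theorem 3.8]{FKPT}. The level $2$ in Corollary \ref{infinite} is optimal, because the identity map $\oss_1\oc\oss_1\to\oss_1\omax\oss_1$ is positive \cite[Theorem 3.7]{FKPT}. By symmetry, Theorem \ref{groups} leaves one case undecided.

\begin{question}\label{q}
Suppose that $\bar\fu\neq\lgG$ and $\bar\fv\neq\lgH$, and that both sets are closed under squaring. Can the identity map $\oss(\fu)\oc\oss(\fv)\to\oss(\fu)\omax\oss(\fv)$ be $2$-positive?
\end{question}

\begin{thebibliography}{99}

\bibitem{A1} W.~Arveson, \emph{The noncommutative Choquet boundary}, J. Amer. Math. Soc. \textbf{21} (2008), 1065--1084.

\bibitem{A2} W.~Arveson, \emph{The noncommutative Choquet boundary II: hyperrigidity}, Israel J. Math. \textbf{184} (2011), 349--385.

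\bibitem{ALPP} G.~Aubrun, L.~Lami, C.~Palazuelos and M.~Pl\'avala, \emph{Entangleability of cones}, Geom. Funct. Anal. \textbf{31} (2021), 181--205.

\bibitem{C} M.-D.~Choi, \emph{Positive linear maps on C$^*$-algebras}, Canad. J. Math. \textbf{24} (1972), 520--529.

\bibitem{CHSH} J.~F.~Clauser, M.~A.~Horne, A.~Shimony and R.~A.~Holt, \emph{Proposed experiment to test local hidden-variable theories}, Phys. Rev. Lett. \textbf{23} (1969), 880--884.

\bibitem{DK} K.~R.~Davidson and M.~Kennedy, \emph{Noncommutative Choquet theory}, arXiv:1905.08436.

\bibitem{DM} M.~A.~Dritschel and S.~A.~McCullough, \emph{Boundary representations for families of representations of operator algebras and spaces}, J. Operator Theory \textbf{53} (2005), 159--167.

\bibitem{F1} D.~Farenick, \emph{The operator system of Toeplitz matrices}, arXiv:2103.16546.

\bibitem{F2} D.~Farenick, \emph{Categorical relations and bipartite entanglement in tensor cones for Toeplitz and Fej\'er--Riesz operator systems}, arXiv:2312.01462.

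\bibitem{FKPT} D.~Farenick, A.~S.~Kavruk, V.~I.~Paulsen and I.~G.~Todorov, \emph{Operator systems from discrete groups}, Comm. Math. Phys. \textbf{329} (2014), 207--238. Numbering follows the 2012 arXiv version.

\bibitem{FMMS} D.~Farenick, R.~Maleki, S.~Medina Varela and S.~Singla, \emph{Representations of noncommutative cubes and prisms}, arXiv:2601.16902.

\bibitem{KLTS} E.~T.~A.~Kakariadis, M.~Leimbach, I.~G.~Todorov and W.~D.~van Suijlekom, \emph{Operator systems and positive extensions over discrete groups}, arXiv:2603.29958.

\bibitem{K1} A.~S.~Kavruk, \emph{The weak expectation property and Riesz interpolation}, arXiv:1201.5414.

\bibitem{K2} A.~S.~Kavruk, \emph{On a non-commutative analogue of a classical result of Namioka and Phelps}, arXiv:1412.7936.

\bibitem{K3} A.~S.~Kavruk, \emph{Relative weak injectivity for operator systems}, arXiv:1802.06917.

\bibitem{KPTT1} A.~S.~Kavruk, V.~I.~Paulsen, I.~G.~Todorov and M.~Tomforde, \emph{Tensor products of operator systems}, J. Funct. Anal. \textbf{261} (2011), 267--299.

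\bibitem{KPTT2} A.~S.~Kavruk, V.~I.~Paulsen, I.~G.~Todorov and M.~Tomforde, \emph{Quotients, exactness, and nuclearity in the operator system category}, Adv. Math. \textbf{235} (2013), 321--360.

\bibitem{KS} M.~Kennedy and E.~Shamovich, \emph{Noncommutative Choquet simplices}, arXiv:1911.01023.

\bibitem{KW} E.~Kirchberg and S.~Wassermann, \emph{C$^*$-algebras generated by operator systems}, J. Funct. Anal. \textbf{155} (1998), 324--351.

\bibitem{NP} I.~Namioka and R.~R.~Phelps, \emph{Tensor products of compact convex sets}, Pacific J. Math. \textbf{31} (1969), 469--480.

\bibitem{P} V.~I.~Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.

\bibitem{Pi} G.~Pisier, \emph{A simple proof of a theorem of Kirchberg and related results on C$^*$-norms}, J. Operator Theory \textbf{35} (1996), 317--335.

\end{thebibliography}

\end{document}
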